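\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\sU}{\mathsf U}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Conformal nets from the braid group $\B_\infty$}
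\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L53, 81T05; Secondary 20F36, 18M15, 81T40}
\keywords{Braidable sequences, braided tensor categories, conformal nets, reconstruction problem, scaling limits}

\begin{abstract}
A unitary braided tensor category produces braidable sequences in the sense of Gohm and K\"ostler. We show that a sum of $n$ centred terms has operator norm $O(n^{1-h})$, where $h$ is the spin of the charge carried by the terms. Our main result is that, for $0<h<1/2$, this exponent is attained if and only if the braid statistics of the charge occurs in a conformal net, in a sector of lowest weight $h$. The net is constructed from the braiding. Positivity of the energy and M\"obius invariance are deduced from the growth rate alone. If the category generated by the charge has no nontrivial bosons, all of it is realized by sectors of the net. This gives a necessary and sufficient criterion, in terms of norms of explicit finite matrices, for reconstructing a chiral conformal field theory from a generator of weight below $1/2$.
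\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction and main results}

Let $\B_\infty$ be the union of Artin's braid groups $\B_n$. It has generators $\sigma_1,\sigma_2,\ldots$ and relations
\[
\sigma_i\sigma_{i+1}\sigma_i=\sigma_{i+1}\sigma_i\sigma_{i+1},\qquad
\sigma_i\sigma_j=\sigma_j\sigma_i\quad(|i-j|>1).
\]
Gohm and K\"ostler \cite{GK09} turned this group into a distributional symmetry. They called a random sequence \emph{braidable} if it is generated from its first term by a suitable action of $\B_\infty$. They proved that such a sequence is spreadable, hence conditionally independent by the de Finetti theorem of \cite{Ko10}. They also asked for a specifically braided probability theory, beginning with the spectral study of sums of the elements
\[
\gamma_j=\sigma_1\cdots\sigma_{j-1}\,\sigma_j\,\sigma_{j-1}^{-1}\cdots\sigma_1^{-1}.
\]

Braid groups also describe the statistics of superselection sectors in low-dimensional quantum field theory \cite{FRS89}. In particular, the sectors of a conformal net form a unitary braided tensor category. The \emph{reconstruction problem} asks for a way back from the category to the net, and it is open in general. The positive results we know of assemble the required theory from existing ones, by orbifolds, cosets and extensions; see \cite{EG22,La26,VR26}. Jones tried to obtain the net directly from the combinatorial data and found an obstruction to his limit procedure \cite{Jo18}. Scaling limits of lattice models have been carried out for free fermions \cite{OS23}. M\"obius symmetry can be produced by modular theory \cite{Wi93,GLW98}, but positive energy, or a half-sided modular inclusion which encodes it, is then part of the input.

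In this paper we connect the two subjects. The rate in the law of large numbers for a braidable sequence, measured in operator norm, decides whether a conformal net with the given statistics and a given small weight exists.

Throughout, $\cC$ is a rigid $C^*$-tensor category with simple unit $\one$ and unitary braiding $c$. Conventions and quoted results are collected in Appendix~\ref{app}. A simple object $f$ has a dimension $d_f$ and a twist $\theta_f$. Its \emph{spin} is the number $s(f)\in[0,1/2]$ with $\theta_f=e^{\pm2\pi i s(f)}$. For every object $X$ the braiding defines a representation of $\B_n$ in $\End(X^{\ot n})$.

Given objects $X_0,X$ and $x\in\End(X_0\ot X)$, let $\B_n$ act on the factors $X$ and put
\[
x_j=b_j^*(x\ot1)b_j\in\End(X_0\ot X^{\ot n}),\qquad b_j=\sigma_1\cdots\sigma_{j-1}.
\]
This sequence is braidable with respect to the normalized trace. For $X_0=X$ and $x=c_{X,X}$ it represents the sequence $(\gamma_j)$.

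\begin{Definition}
Let $\hat x\colon X\to\bar X_0\ot X_0\ot X$ correspond to $x$ under Frobenius reciprocity. A simple object $f$ is a \emph{charge} of $x$ if $(T\ot1_X)\hat x\ne0$ for some $T\colon\bar X_0\ot X_0\to f$. We call $x$ \emph{centred} if $\one$ is not a charge of $x$.
\end{Definition}

If $X$ is simple, being centred means that the partial trace of $x$ over $X$ vanishes. Our first result says that the growth of partial sums depends only on the charges and is limited by their spins.

\begin{Theorem}\label{thm:growth}
To each simple object $f\not\cong\one$ belongs a number $\kappa(f)\le1-s(f)$ with the following property. Let $x\ne0$ be centred, and put $\kappa=\max\kappa(f)$ and $s=\min s(f)$, where $f$ runs through the charges of $x$. Then there are $C,C'>0$ such that
\[
C'n^{\kappa}\le\|x_1+\cdots+x_n\|\le\min\{n^{\kappa+o(1)},\,Cn^{1-s}\}.
\]
\end{Theorem}

Our main result determines when $\kappa(f)=1-s(f)$. To state it we need a matrix $D_n(f)$ whose rows and columns are indexed by subsets of $\{1,\ldots,n\}$. If $j$ is the $r$-th smallest element of $S$, the entry in row $S\setminus\{j\}$ and column $S$ is $\sigma_1\cdots\sigma_{r-1}\in\End(f^{\ot|S|})$. All other entries are zero. We say that the statistics of a sector is \emph{contained} in that of $f$ if, for every $n$, its representation of $\C[\B_n]$ factors through the image of $\C[\B_n]$ in $\End(f^{\ot n})$. The category $\Rep\cA$ of a conformal net $\cA$ has two mutually opposite braidings, and we allow either.

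\begin{Theorem}\label{thm:main}
Let $f$ be a simple object of spin $h$ with $0<h<1/2$, and let $\langle f\rangle$ be the rigid subcategory it generates. Consider the following assertions:
\begin{enumerate}
\item[(a)] $\kappa(f)=1-h$;
\item[(b)] $\|D_n(f)\|\ge\frac13n^{1-h}$ for all $n$;
\item[(c)] some conformal net has an irreducible sector of lowest weight $h$ whose statistics is contained in that of $f$;
\item[(d)] there are a conformal net $\cA$ and a fully faithful unitary braided tensor functor $\langle f\rangle\to\Rep\cA$ taking $f$ to a sector of lowest weight $h$.
\end{enumerate}
Then {\rm(a)} $\Leftrightarrow$ {\rm(b)} $\Leftrightarrow$ {\rm(c)} $\Leftarrow$ {\rm(d)}. If $\one$ is the only simple object of spin $0$ in $\langle f\rangle$, all four are equivalent.
\end{Theorem}

Condition (b) involves only finite-dimensional representations of braid groups. It mentions no Hamiltonian, no continuous symmetry and no convergence of correlation functions. Yet it produces a quantum field theory. Conversely, if the theory in (c) does not exist, the norm of a single finite matrix proves this.

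The implication (c) $\Rightarrow$ (a) computes growth rates. For the Hecke algebra example of \cite{GK09} it leads to the following formula.

\begin{Theorem}\label{thm:hecke}
Let $N,k\ge2$. In the Jones--Wenzl representation of $\B_\infty$ belonging to $SU(N)$ at level $k$,
\[
\Big\|\sum_{j=1}^n\big(\gamma_j-\tr(\gamma_j)\big)\Big\|\asymp n^{\max(N,k)/(N+k)}.
\]
\end{Theorem}

Theorem~\ref{thm:main} does not settle the full reconstruction problem. It needs a generator of weight below $1/2$. Our nets are M\"obius covariant, and we do not prove that they are diffeomorphism covariant or completely rational. Nor do we verify (b) for a category that is not already known to come from conformal field theory.

In Section~\ref{sec:fields} we introduce ordered families of fields and the exponent $\kappa(f)$. Section~\ref{sec:spin} contains the spin bound, in a form valid in each state separately. Section~\ref{sec:lower} proves (c) $\Rightarrow$ (a). The converse takes three steps. In Section~\ref{sec:limit} we magnify nearly extremal states and obtain a scale-invariant state. Because the growth is extremal, its two-point function has one-sided spectrum. In Section~\ref{sec:mobius} the braid relations propagate this property to all correlation functions, which turn out to be M\"obius invariant. Section~\ref{sec:net} constructs the net and its sectors. Examples follow in Section~\ref{sec:examples}.

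\section{Ordered fields and growth exponents}\label{sec:fields}

The following formalism is a version of the exchange algebras of \cite{FRS89}. Let $Y$ be an object of a left module $C^*$-category over $\cC$. A \emph{field of charge $U\in\cC$} is a morphism $\psi\colon Y\to U\ot Y$. If $\chi$ is another field and $T\colon U\to U'$, we put
\[
T\cdot\psi=(T\ot1_Y)\psi,\qquad
\psi\times\chi=(1_U\ot\chi)\psi,\qquad
\bar\psi=(1_{\bar U}\ot\psi^*)(R_U\ot1_Y).
\]
The product $\times$ is associative, and $\|\bar\psi\|^2\le d_U\|\psi\|^2$. If $\psi$ and $\chi$ both have charge $U$, the conjugate equations give
\begin{equation}\label{eq:adj}
\chi^*\psi=\bar R_U^*\cdot(\psi\times\bar\chi),\qquad
\bar\chi^*\bar\psi=R_U^*\cdot(\bar\psi\times\chi).
\end{equation}

We write $\psi^\sharp$ for either $\psi$ or $\bar\psi$. A \emph{word} in a set of fields is an expression $T\cdot(\psi_1^\sharp\times\cdots\times\psi_k^\sharp)$ with $k\ge0$. Products and conjugates of words are words. The fields \emph{generated} by the set are the norm limits of linear combinations of words. Those of charge $\one$, the \emph{neutral} ones, form a $C^*$-algebra.

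\begin{Definition}
For fields $\psi,\chi$ of charges $U,V$ we write $\psi\prec\chi$ if
\[
\chi\times\psi=c_{U,V}\cdot(\psi\times\chi).
\]
A family $\psi_1,\ldots,\psi_n$ is \emph{ordered} if $\psi_i^\sharp\prec\psi_j^\sharp$ for $i<j$, for all four choices. For simple $f$, let $a_n(f)$ be the supremum of $\|\psi_1+\cdots+\psi_n\|$ over all ordered families of contractions of charge $f$, in all module categories.
\end{Definition}

By naturality of $c$ and the hexagon identities, $\prec$ is stable under $T\cdot{}$ and under products on either side. Hence, if $(\psi_j)$ is ordered and $\chi_j$ is generated by $\psi_j$, then $(\chi_j)$ is ordered.

The basic example lives in $\cC$ itself, with $Y=X^{\ot n}$. For $\phi\colon X\to f\ot X$ put
\[
\phi_j=(c_{X^{\ot(j-1)},f}\ot1)(1\ot\phi\ot1)=(1_f\ot b_j^*)(\phi\ot1)b_j .
\]
Naturality gives $\phi_i\prec\phi'_j$ for $i<j$ and any two such morphisms $\phi,\phi'$. It also shows that the conjugate of $\phi_j$ is $(\bar\phi)_j$. So $(\phi_j)$ is ordered. For $X=\one\oplus f$, let $\phi$ identify the summand $f$ of $X$ with the summand $f\ot\one$ of $f\ot X$ and vanish on $\one$. Then $\sum_j\phi_j=D_n(f)$.

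\begin{Lemma}\label{lem:fekete}
The limit $\kappa(f):=\lim\log a_n(f)/\log n$ exists, and $a_n(f)\ge n^{\kappa(f)}$ for all $n$.
\end{Lemma}
\begin{proof}
The sequence $a_n=a_n(f)$ is nondecreasing and $1\le a_n\le n$. Sums over consecutive blocks of an ordered family form an ordered family, so $a_{mn}\le a_ma_n$. Fekete's argument shows that the limit exists and is the infimum over $n\ge2$.
\end{proof}

\begin{Lemma}\label{lem:compress}
Let $v_1,\ldots,v_n$ be isometric fields of charge $Z$ with $v_i\prec v_j$ for $i<j$, and let $\phi\colon Z\to f\ot Z$. Then
\[
\Big\|\sum_j(1_f\ot v_j^*)(\phi\cdot v_j)\Big\|\le\Big\|\sum_j\phi_j\Big\|.
\]
\end{Lemma}
\begin{proof}
The field $v=v_1\times\cdots\times v_n$ is an isometry. We have $b_j\cdot v=v_j\times v'$, where $v'$ is the product of the other factors. Since $v'^*v'=1$, it follows that
\[
(1_f\ot v^*)(\phi_j\cdot v)=(1_f\ot v_j^*)(\phi\cdot v_j).\qedhere
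\]
\end{proof}

Every nonzero basic example is extremal up to a constant.

\begin{Proposition}\label{prop:universal}
Let $f\not\cong\one$ be simple and $0\ne\phi\colon X\to f\ot X$. Then $\|\phi_1+\cdots+\phi_n\|\asymp a_n(f)$. Moreover, $\frac13a_n(f)\le\|D_n(f)\|\le a_n(f)$.
\end{Proposition}
\begin{proof}
Only the lower bounds need proof. Put $Z=X\ot\bar X$ and $\Phi=\phi\ot1_{\bar X}$. Braiding all factors $\bar X$ to the right shows that $\|\sum\Phi_j\|=\|\sum\phi_j\|$. Let $e=d_X^{-1/2}\bar R_X$. By Frobenius reciprocity $(1_f\ot e^*)\Phi\ne0$. As $f$ is simple, this morphism equals $\lambda t^*$ with $\lambda>0$ and an isometry $t\colon f\to Z$. Also $t^*e=0$, since $f\not\cong\one$.

Let $(\psi_j)$ be an ordered family of contractions of charge $f$, and let $0<\varepsilon<1$. The fields
\[
v_j=e\cdot(1-\varepsilon^2\psi_j^*\psi_j)^{1/2}+\varepsilon\,t\cdot\psi_j
\]
are isometric and ordered. Expanding, we find
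\[
(1_f\ot v_j^*)(\Phi\cdot v_j)=\varepsilon\lambda\psi_j+\varepsilon(1_f\ot\psi_j^*)(\nu\ot1_Y)+\varepsilon^2r_j .
\]
Here $\nu=(1_f\ot t^*)\Phi e$, the field $r_j$ is generated by $\psi_j$, and $\|r_j\|\le C$ with $C$ depending only on $\phi$. The second term is antilinear in $\psi_j$. So it cancels when we subtract $i$ times the same expression for the family $(i\psi_j)$. By Lemma~\ref{lem:compress},
\[
\varepsilon\lambda\Big\|\sum\psi_j\Big\|\le\Big\|\sum\phi_j\Big\|+C\varepsilon^2a_n(f).
\]
Take the supremum over $(\psi_j)$ and choose $\varepsilon$ small.

For $D_n(f)$ use $Z=\one\oplus f$, with the two inclusions as $e$ and $t$. The compression is then $\varepsilon(1_f\ot(1-\varepsilon^2\psi_j^*\psi_j)^{1/2})\psi_j$, which is within $\varepsilon^3$ of $\varepsilon\psi_j$. Hence $(\varepsilon-\varepsilon^3)a_n(f)\le\|D_n(f)\|$, and we take $\varepsilon=1/2$.
\end{proof}

\section{A law of large numbers governed by spin}\label{sec:spin}

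Let $\psi,\chi$ be an ordered pair of simple charge $f$. By \eqref{eq:adj} and \eqref{eq:twist},
\begin{equation}\label{eq:spin}
\bar\psi^*\bar\chi=R_f^*\cdot(\bar\chi\times\psi)=R_f^*c_{f,\bar f}\cdot(\psi\times\bar\chi)=\theta_f^{-1}\chi^*\psi .
\end{equation}
So an ordered family has two positive Gram matrices which differ, off the diagonal, by a phase. This limits their size.

\begin{Theorem}\label{thm:spin}
Let $\psi_1,\ldots,\psi_n$ be an ordered family of simple charge $f$, with sum $S$. For every state $\omega$ on $\End(Y)$,
\[
\omega(S^*S)\le50\,n^{1-2s(f)}\sum_j\omega(\psi_j^*\psi_j+\bar\psi_j^*\bar\psi_j).
\]
In particular $a_n(f)\le10\,d_f^{1/2}\,n^{1-s(f)}$.
\end{Theorem}
\begin{proof}
The matrices $G_{jk}=\omega(\psi_j^*\psi_k)$ and $G'_{jk}=\omega(\bar\psi_k^*\bar\psi_j)$ are positive semidefinite. By \eqref{eq:spin}, $G'_{jk}=\theta G_{jk}$ for $j<k$, where $\theta=\theta_f$. Conjugating both matrices if necessary, we may assume that $\theta=e^{2\pi is}$ with $s=s(f)$. Let $D=\sum_j(G_{jj}+G'_{jj})$. If $s=1/2$, then $G+G'$ is diagonal and $\sum G_{jk}\le D$.

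Otherwise let $\beta=1-2s\in(0,1]$ and
\[
K(x)=(1+ix)^{-\beta}=\frac1{\Gamma(\beta)}\int_0^\infty t^{\beta-1}e^{-t}e^{-ixt}\,dt .
\]
Both $K$ and $\bar K$ are positive definite functions. For $x\ge1$,
\[
|K(x)+\theta\bar K(x)|=2|K(x)|\sin\big(\beta\arctan(1/x)\big)\le2\beta x^{-1-\beta}.
\]
Since $\sum_j|G_{j,j+x}|\le D$ and $\sum_{x\ge1}\beta x^{-1-\beta}\le2$, we obtain
\[
\sum_{j,k}K(k-j)G_{jk}\le\sum_{j,k}\big(K(k-j)G_{jk}+\bar K(k-j)G'_{jk}\big)\le9D .
\]
The same holds if both matrices are multiplied entrywise by $e^{-i(k-j)t_0}$. In terms of $g(t)=\sum e^{-i(k-j)t}G_{jk}\ge0$ this says
\[
\frac1{\Gamma(\beta)}\int_0^\infty t^{\beta-1}e^{-t}g(t_0+t)\,dt\le9D\qquad(t_0\in\R).
\]
Let $g$ attain its maximum $M$ at $t_0$. Bernstein's inequality $|g''|\le n^2M$ gives $g\ge M/2$ on $[t_0,t_0+1/n]$. Hence $\omega(S^*S)=g(0)\le M\le18e\,\Gamma(\beta+1)n^\beta D\le50n^\beta D$.
\end{proof}

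\begin{proof}[Proof of Theorem~\ref{thm:growth} and of {\rm(a)} $\Leftrightarrow$ {\rm(b)} in Theorem~\ref{thm:main}]
Frobenius reciprocity in the factor $X_0$ changes norms at most by the factor $d_{X_0}^{1/2}$, and it takes $x_j$ to $(\hat x)_j$. Decompose $\bar X_0\ot X_0$ into simple objects. Proposition~\ref{prop:universal} then gives $\|x_1+\cdots+x_n\|\asymp\max a_n(f)$, where the maximum is over the charges of $x$. Now apply Lemma~\ref{lem:fekete} and Theorem~\ref{thm:spin}. The same three results give (a) $\Leftrightarrow$ (b).
\end{proof}

\begin{Remark}
Multiplying an exchange relation by a fractional power of the distance is familiar from the $Z$-algebras of \cite{LW84}. Examples of bounded chiral fields of weight at most $1/2$ are known from compressions of free fermions \cite{Re97,Wa98}. Theorem~\ref{thm:spin} presupposes no field theory.
\end{Remark}

\section{Ordered fields generated by a conformal net}\label{sec:lower}

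A light sector makes sums of charge transporters large. The idea of extracting a lowest weight vector from shrinking local operators is due to Fredenhagen and J\"or{\ss} \cite{FJ96}.

\begin{Theorem}\label{thm:lower}
Let $f\not\cong\one$ be simple. Suppose that a conformal net $\cA$ has a sector of lowest weight $h>0$ whose statistics is contained in that of $f$. Then $\kappa(f)\ge1-h$.
\end{Theorem}
\begin{proof}
Fix intervals $I_0\Subset I$. Realize the sector on the vacuum Hilbert space as an endomorphism $\varrho$ localized in $I_0$. Let $\sU_\varrho$ be its representation of $\widetilde G$, and let $\zeta$ be a lowest weight unit vector. By the Reeh--Schlieder theorem there is a unitary $w\in\cA(I_0)$ with $\langle\zeta,w\Omega\rangle\ne0$.

Let $g_1,\ldots,g_n\in\widetilde G$ be such that the $g_jI_0$ are disjoint subintervals of $I$. The unitary $u_j=\sU_\varrho(g_j)w\,\sU(g_j)^*$ intertwines an endomorphism $\varrho_j$ localized in $g_jI_0$ with $\varrho$. It lies in $\cA(I)$ by Haag duality. Regard the endomorphisms localized in $I$ as a module category in which every element of $\cA(I)$ is a morphism between any two objects. With $Y=\mathrm{id}$, each $u_j$ is then a field of charge $\varrho$, and $u_i\times u_j=\varrho(u_j)u_i$. Number the intervals so that $c_{\varrho_i,\varrho_j}=1$ for $i<j$. Naturality of $c$ gives $u_i\prec u_j$.

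Apply Lemma~\ref{lem:compress} to the fields $2^{-1/2}(1\oplus\lambda_ju_j)$ of charge $\mathrm{id}\oplus\varrho$, with suitable phases $\lambda_j$. Using the hypothesis on the statistics, we get
\begin{equation}\label{eq:transport}
\sum_j|\langle\zeta,\sU_\varrho(g_j)w\Omega\rangle|\le\Big\|\sum_j\lambda_ju_j\Big\|\le2\|D_n(\varrho)\|\le2\|D_n(f)\|\le2a_n(f).
\end{equation}

If $g$ maps the point $z$ of the unit disc to $0$, the formula for coherent vectors in a lowest weight representation gives
\[
|\langle\zeta,\sU_\varrho(g)w\Omega\rangle|=(1-|z|^2)^h|F(z)|,
\]
with $F$ holomorphic and $F(0)\ne0$. Take an open arc at positive distance from $I_0$. By Schwarz reflection, $F$ cannot tend to $0$ at all of its points. So there are $z_m$ converging to a point of the arc with $|F(z_m)|\ge\delta>0$. The corresponding interval $gI_0$ has length $O(1-|z_m|)$. Composing $g$ with rotations, we place $n_m\asymp(1-|z_m|)^{-1}$ disjoint copies of it in $I$. By \eqref{eq:transport}, $a_{n_m}(f)$ is at least a fixed multiple of $n_m^{1-h}$.
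\end{proof}

This proves (c) $\Rightarrow$ (a) in Theorem~\ref{thm:main}. The implication (d) $\Rightarrow$ (c) is clear.

\section{A scaling limit with one-sided spectrum}\label{sec:limit}

In Sections~\ref{sec:limit}--\ref{sec:net} we assume that $\cC=\langle f\rangle$, that $0<h=s(f)<1/2$ and that $\kappa(f)=1-h$. An ordered family read backwards is ordered for the opposite braiding. Thus $\kappa(f)$ is the same for both braidings, and we may assume
\[
\theta_f=e^{-2\pi ih}.
\]

\begin{Definition}
A \emph{local field} assigns to each bounded interval $I=[a,b)\subset\R$ a field $\psi(I)$ of charge $f$, additively in $I$. We require that $\|\psi(I)\|\le K|I|^{1-h}$ for some constant $K$, and that $\psi(I),\psi(J)$ is an ordered pair whenever $I$ lies to the left of $J$.
\end{Definition}

Let $\cF_U$ be the space of fields of charge $U$ generated by a local field. Let $\cF_U(I)$ be the part generated by the subintervals of $I$. The next construction is modelled on the scaling algebras of \cite{BV95} and on the magnification of measures in \cite{Fu08}. The point is that the limit does not vanish.

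\begin{Proposition}\label{prop:limit}
There are a local field $\psi$ and a state $\omega$ on $\cF_\one$ such that:
\begin{enumerate}
\item[(i)] the substitutions $\psi(I)\mapsto\lambda^{h-1}\psi(b+\lambda I)$, for $b\in\R$ and $\lambda>0$, define an action of the affine group on $\cF_\one$, and $\omega$ is an extremal invariant state;
\item[(ii)] $\omega(Q[0,1))>0$, where $Q(I)=\psi(I)^*\psi(I)+\bar\psi(I)^*\bar\psi(I)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
By Lemma~\ref{lem:fekete} there is, for each $n$, an ordered family of contractions $\psi^{(n)}_0,\ldots,\psi^{(n)}_{n-1}$ whose sum has norm at least $\frac12n^{1-h}$. Consider bounded sequences of morphisms modulo null sequences, and put
\[
\psi^0(I)=\Big(n^{h-1}\sum_{j/n\in I}\psi_j^{(n)}\Big)_n .
\]
By Theorem~\ref{thm:spin} this is a local field. Choose a state $\omega_0$ with $\delta:=\omega_0(\psi^0[0,1)^*\psi^0[0,1))>0$, and write $q(I)=\omega_0(Q^0(I))$.

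Any grid of mesh $\lambda$ cuts $[0,1)$ into at most $1/\lambda$ full cells $J$ and two remnants. The fields of the remnants have norm at most $K\lambda^{1-h}$. For small $\lambda$, Theorem~\ref{thm:spin} therefore gives $\delta/2\le50\lambda^{2h-1}\sum_Jq(J)$. Averaging over the position of the grid, we find
\begin{equation}\label{eq:scales}
\int_0^1\lambda^{2h-2}\,q[b,b+\lambda)\,db\ge\delta/100\qquad\text{for all small }\lambda .
\end{equation}

Now pass to bounded families of morphisms indexed by $(b,\lambda)$, and put $\psi(I)=(\lambda^{h-1}\psi^0(b+\lambda I))_{b,\lambda}$. This is a local field, and the affine group acts by permuting the indices. Let $\omega$ be a weak$^*$ limit point, as $T\to\infty$, of the states
\[
A\mapsto\frac1T\int_{e^{-T}}^1\int_0^1\omega_0(A_{b,\lambda})\,db\,\frac{d\lambda}\lambda .
\]
A substitution $(b,\lambda)\mapsto(b+\lambda b',\lambda\lambda')$ changes this probability measure by $O(1/T)$ in total variation. So $\omega$ is invariant, and it satisfies (ii) by \eqref{eq:scales}. By the Krein--Milman theorem some extremal invariant state satisfies (ii) as well.
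\end{proof}

Fix $\psi$ and $\omega$. Let $H_U$ be the Hilbert space obtained from $\cF_U$ and the inner product $\omega(\chi^*\chi')$. We write $\chi\Omega$ for the class of $\chi$. A morphism $T$ of $\cC$ acts by $\chi\Omega\mapsto(T\cdot\chi)\Omega$. A field $\chi\in\cF_V$ defines operators
\[
m(\chi)\colon H_U\to H_{U\ot V},\qquad m(\chi)\,\eta\Omega=(\eta\times\chi)\Omega,
\]
with $\|m(\chi)\|\le\|\chi\|$ and $m(\chi)^*m(\chi')=m(\chi^*\chi')$. The affine group acts on each $H_U$ by a strongly continuous unitary representation.

Integration by parts defines $\psi^\sharp(a)=\int a\,d\psi^\sharp$ for Schwartz functions $a$, and for piecewise $C^1$ functions of compact support. If $a$ is supported in $\bar I$, then
\begin{equation}\label{eq:var}
\|\psi^\sharp(a)\|\le C|I|^{1-h}\operatorname{Var}(a),
\end{equation}
where $\operatorname{Var}$ is the total variation on $\R$. From now on words are formed from the fields $\psi(a)$ with $a\in C_c^\infty(\R)$. They generate the same spaces $\cF_U(I)$. We put $\hat a(p)=\int a(x)e^{ipx}dx$.

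\begin{Lemma}\label{lem:chiral}
There is $A>0$ such that $\|\psi^\sharp(a)\Omega\|^2=A\int_0^\infty|\hat a(p)|^2p^{2h-1}dp$ for all Schwartz functions $a$.
\end{Lemma}
\begin{proof}
By translation invariance and the Bochner--Schwartz theorem, $\|\psi(a)\Omega\|^2$ is the integral of $|\hat a|^2$ against a positive measure. By dilation invariance this measure is $A_\pm|p|^{2h-1}dp$ on $\pm p>0$, with no atom at $0$. So for $x<y$ the kernel of $\omega(\psi(x)^*\psi(y))$ is
\[
\Gamma(2h)(y-x)^{-2h}\big(A_+e^{i\pi h}+A_-e^{-i\pi h}\big).
\]
The same holds for $\bar\psi$, with constants $B_\pm\ge0$. Relation \eqref{eq:spin} now reads
\[
B_+e^{i\pi h}+B_-e^{-i\pi h}=e^{2\pi ih}\big(A_+e^{-i\pi h}+A_-e^{i\pi h}\big).
\]
Divide by $e^{i\pi h}$ and take imaginary parts. Since $\sin2\pi h>0$, we get $A_-=B_-=0$, and then $A_+=B_+$. This number is positive by Proposition~\ref{prop:limit}(ii).
\end{proof}

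For a bounded open interval $I$ let $N_I$ be the set of $g\in G=PSL_2(\R)$ without a pole in $\bar I$. It is a contractible neighbourhood of the identity, so we also regard it as a subset of $\widetilde G$. For $g\in N_I$ and $a\in C_c^\infty(I)$ put
\[
(g\cdot a)(gx)=g'(x)^{h-1}a(x).
\]
We call a word \emph{separated} if its test functions are supported in pairwise disjoint closed intervals. Because $h<1/2$, there are no contact terms:

\begin{Lemma}\label{lem:contact}
Every word with test functions in $C_c^\infty(I)$ is a norm limit of sums of separated words with test functions in $C_c^\infty(I)$. The convergence persists if all test functions are transformed by a fixed $g\in N_I$.
\end{Lemma}
\begin{proof}
Let $a_1,\ldots,a_k$ be the test functions. Cut $I$ into $n$ equal cells. Choose smooth $u_i$ of variation $2$, supported inside the $i$-th cell and equal to $1$ there except on two end pieces of length $n^{-3}$. By \eqref{eq:var},
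\[
\|\psi^\sharp(u_ia_l)\|=O(n^{h-1}),\qquad \sum_i\psi^\sharp(u_ia_l)\to\psi^\sharp(a_l).
\]
So the word is the limit of the sum, over all $(i_1,\ldots,i_k)$, of the words with test functions $u_{i_l}a_l$.

By inclusion--exclusion, the part with non-distinct indices is a fixed linear combination of sums over tuples that are constant on the blocks of a partition. Each of these partitions has a block of size at least $2$. In such a sum, first carry out the summations belonging to singletons, which give bounded fields. Estimate the other summations by the triangle inequality. Each contributes $O(n\cdot n^{2(h-1)})$, which tends to $0$. The same estimates hold after applying $g$.
\end{proof}

\section{Positive energy and M\"obius invariance from braiding}\label{sec:mobius}

Lemma~\ref{lem:chiral} constrains only the first factor of a word. To reach the other factors, we cancel the braiding against algebraic sections of a flat bundle. The argument is modelled on the proof that correlation functions of local chiral fields are rational; compare \cite{NT01}.

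Fix an object $U$ and $k\ge1$. Attach to each $j\le k$ one of the fields $\psi,\bar\psi$, and call it $\psi^j$ and its charge $f_j$. Let $\Conf_k\subset\C^k$ be the set of tuples with distinct entries. Its real points form the chambers $C_\pi=\{x_{\pi(1)}<\cdots<x_{\pi(k)}\}$. Put
\[
f_\pi=f_{\pi(1)}\ot\cdots\ot f_{\pi(k)},\qquad
\Psi_\pi(x)=\psi^{\pi(1)}(x_{\pi(1)})\times\cdots\times\psi^{\pi(k)}(x_{\pi(k)}).
\]
For $T\in\Hom(f_\pi,U)$, the kernel theorem makes $(T\cdot\Psi_\pi)\Omega$ a tempered $H_U$-valued distribution on $\R^k$. Choose $r$ such that all these distributions extend to the $C^r$ functions whose derivatives decrease rapidly.

Define a unitary local system $\cL$ on $\Conf_k$ as follows. Its fibre over $C_\pi$ is $\Hom(f_\pi,U)$. When a point $j$ moves to the left past its neighbour $i$ through the upper half-plane, the parallel transport is
\[
T\mapsto T\circ(1\ot c_{f_i,f_j}^{-1}\ot1).
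\]
The braid relations show that this is well defined. By the relation $\prec$, this transport together with the exchange of the two factors leaves $T\cdot\Psi_\pi$ unchanged on $C_\pi$.

The local system descends to the affine variety $\Conf_k/\C$ of configurations modulo translation. Let $\Gamma$ be the module of algebraic sections given by Theorem~\ref{thm:deligne}. Put $\Delta=\prod_{i<j}(z_i-z_j)$. Call $\tau\in\Gamma$ \emph{admissible} if its derivatives of order at most $r$ are $O(|\Delta(z)|(1+|z|)^M)$ for some $M$. For every $\tau\in\Gamma$, the section $\Delta^l\tau$ is admissible if $l$ is large. For admissible $\tau$, the function equal to $\tau$ on $C_\pi$ and to zero elsewhere is $C^r$. So we can define a tempered distribution
\[
F_\tau(b)=\sum_\pi\int_{C_\pi}b(x)\,\big(\tau(x)\cdot\Psi_\pi(x)\big)\Omega\,dx .
\]

\begin{Lemma}\label{lem:orthant}
$F_\tau(b)=0$ whenever $\hat b$ has compact support disjoint from $[0,\infty)^k$.
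\end{Lemma}
\begin{proof}
By a partition of unity we may assume that $\hat b$ is supported in $\{p_j\le-\delta\}$ for some $j$ and some $\delta>0$. On each chamber move the factor $\psi^j$ to the first place. This is legitimate for test functions with compact support in the chamber. It extends to $b\tau$, which vanishes on the walls together with its first $r$ derivatives. We obtain
\[
F_\tau(b)=\sum_{\pi'}\int b(x)\,\big(\tau_{\pi'}(x)\cdot(\psi^j(x_j)\times\Psi_{\pi'}(x'))\big)\Omega\,dx .
\]
Here $x'$ denotes the other variables and $\pi'$ their order. The function $\tau_{\pi'}$ vanishes unless $x'\in C_{\pi'}$. In that case $\tau_{\pi'}(x)$ is the transport of $\tau(x)$ along a path which takes $x_j$ through the upper half-plane to the far left.

Hence $\tau_{\pi'}$ extends holomorphically to $\operatorname{Im}x_j>0$, continuously up to the boundary and with polynomial growth. It follows that the Fourier transform of $b\tau_{\pi'}$ is also supported in $\{p_j\le-\delta\}$. By mollifying, we approximate $b\tau_{\pi'}$ by Schwartz functions with this property. These are annihilated, because
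\[
(\psi^j(a)\times\chi)\Omega=m(\chi)\psi^j(a)\Omega=0
\]
whenever $\hat a$ vanishes on $[0,\infty)$, by Lemma~\ref{lem:chiral}.
\end{proof}

\begin{Corollary}\label{cor:energy}
The generator of translations is positive on every $H_U$.
\end{Corollary}
\begin{proof}
Since $\tau$ is translation invariant, $F_\tau$ intertwines diagonal translations of $b$ with translations on $H_U$. By Lemma~\ref{lem:orthant} the vectors $F_\tau(b)$ have nonnegative energy. Admissible sections span every fibre of $\cL$. So every separated word, applied to $\Omega$, is a finite sum of such vectors. Now use Lemma~\ref{lem:contact}.
\end{proof}

For $U=\one$, the vacuum expectation values $T\mapsto\omega(T\cdot\Psi_\pi(x))$ define a distributional section $W$ of the dual system $\cL^*$ over the chambers.

\begin{Corollary}\label{cor:algebraic}
$W$ is the restriction of an algebraic section of $\cL^*$ over $\Conf_k$.
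\end{Corollary}
\begin{proof}
The scalar distribution $\langle\Omega,F_\tau\rangle$ is translation invariant. So its Fourier transform is supported in $[0,\infty)^k\cap\{\sum p_j=0\}=\{0\}$, and it is a polynomial. Consequently, for each $\tau\in\Gamma$, the pairing $\langle\tau,W\rangle$ agrees on all chambers with one regular function on $\Conf_k/\C$. This function depends on $\tau$ linearly over the ring of regular functions. Thus it defines a section of the dual bundle.
\end{proof}

\begin{Theorem}\label{thm:mobius}
The value of $\omega$ on a neutral word with test functions in $C_c^\infty(I)$ is unchanged if these are all transformed by $g\in N_I$.
\end{Theorem}
\begin{proof}
By Lemma~\ref{lem:contact} it suffices to treat separated words. So we must show that $\prod_jg'(x_j)^h\,W(gx)=W(x)$ on the chambers. This is known for affine $g$. We express $W$ in flat frames, so that it becomes a multivalued holomorphic function.

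First let $z_j\to\infty$ while the other points $z'$ stay near a real configuration. On the channel $\one$, the double braiding of $f_j$ with the product of all other charges is the scalar $\theta_f^{-2}$. So a counterclockwise turn of $z_j$ around the other points multiplies $W$ by $\theta_f^2=e^{-4\pi ih}$. Thus $z_j^{2h}W$ is single-valued. By moderate growth it has an expansion
\[
z_j^{2h}W=\sum_{l\le l_0}z_j^l\,W_l(z').
\]
Smear $W$ with fixed test functions in $z'$ and with a translate $a(\,\cdot-t)$ in $z_j$. By \eqref{eq:var} the result stays bounded as $t\to\infty$. Since $2h<1$, this forces $W_l=0$ for $l\ge1$. So $z_j^{2h}W$ is holomorphic at $z_j=\infty$.

Now fix a real configuration $x$. For real $y>\max x_j$ put
\[
\Phi(y)=\prod_j(y-x_j)^{-2h}\;W\Big(\frac1{y-x_1},\ldots,\frac1{y-x_k}\Big).
\]
This function continues analytically along every path in $\C\setminus\{x_1,\ldots,x_k\}$. By the preceding paragraph, each branch is single-valued and bounded near each $x_j$. Hence $\Phi$ is entire. Affine covariance gives, with $t=1/y$,
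\[
\Phi(y)=\prod_j(1-tx_j)^{-2h}\;W\Big(\frac{x_1}{1-tx_1},\ldots,\frac{x_k}{1-tx_k}\Big)
\]
for large real $y$, and therefore near $y=\infty$. So $\Phi(y)\to W(x)$ as $y\to\infty$, and $\Phi$ is constant by Liouville's theorem. This is invariance under $x\mapsto x/(1-tx)$ as long as all $1-tx_j>0$. After a translation we may assume $0\in I$. Then every $g\in N_I$ is such a map followed by an affine one.
\end{proof}

\section{The conformal net and its sectors}\label{sec:net}

By Corollary~\ref{cor:energy}, the usual Reeh--Schlieder argument applies to the vectors $m(\psi^\sharp(a_k))\cdots m(\psi^\sharp(a_1))\Omega$. It shows that $\cF_U(I)\Omega$ is dense in $H_U$ for every bounded open interval $I$.

By \eqref{eq:adj}, inner products of words are values of $\omega$ on words. So Theorem~\ref{thm:mobius} shows that transforming test functions by $g\in N_I$ defines a unitary $\sU(g)$ on $H_U$, independent of $I$. This strongly continuous local representation extends to $\widetilde G$. It has positive energy, and $\Ad\sU(g)$ maps $m(\cF_V(I))$ onto $m(\cF_V(gI))$ for $g\in N_I$. Let $r_t$ be the rotation about $i$ by the angle $t$, and write $\sU(r_t)=e^{itL_0}$.

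\begin{Lemma}\label{lem:rotation}
For simple $U$ we have $e^{2\pi iL_0}=\theta_U^{-1}$ on $H_U$. The lowest eigenvalue of $L_0$ on $H_f$ is $h$.
\end{Lemma}
\begin{proof}
Let $\chi,\chi'$ be separated words of charge $U$ in two fixed intervals with disjoint closures, and let $\chi'$ have $l$ factors. Either kind of word gives a total set of vectors. For small real $t$, the function $u(t)=\langle\chi\Omega,e^{itL_0}\chi'\Omega\rangle$ is the integral, against a test function, of a flat component of
\[
W(x,r_ty)\prod_{j=1}^lr_t'(y_j)^h .
\]
For $\operatorname{Im}t>0$ the map $r_t$ sends $\R$ into a circle in the upper half-plane. So both sides continue holomorphically to $\operatorname{Im}t>0$, and they agree there.

When $t$ increases by $2\pi$, the points $r_ty_j$ perform a counterclockwise full twist. Their total charge is $U$, so the component of $W$ is multiplied by $\theta_U^{-1}\theta_f^l$. The product of the derivatives is multiplied by $e^{2\pi ihl}=\theta_f^{-l}$. Thus $u(t+2\pi)=\theta_U^{-1}u(t)$.

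In particular the spectrum of $L_0$ on $H_f$ lies in $\{h,h+1,\ldots\}$. If both words have one factor, $W$ is a nonzero multiple of $(x-r_ty)^{-2h}$ by Lemma~\ref{lem:chiral}. For suitable test functions, $e^{-iht}u(t)$ then has a nonzero limit as $\operatorname{Im}t\to\infty$. So $h$ is an eigenvalue.
\end{proof}

For bounded $I$, let $\cA(I)$ be the von Neumann algebra on $H_\one$ generated by $m(\cF_\one(I))$. By Lemma~\ref{lem:rotation}, $\sU$ is a representation of $G$ on $H_\one$. So we can define $\cA(gI)=\sU(g)\cA(I)\sU(g)^*$ for all intervals of $S^1=\R\cup\{\infty\}$. This is consistent, because a M\"obius map taking $I$ to a bounded interval belongs to $N_I$.

\begin{Proposition}\label{prop:net}
$\cA$ is a conformal net, and $m$ defines a covariant positive energy representation $\pi_U$ of $\cA$ on each $H_U$. For $\chi\in\cF_V(I)$, the operator $m(\chi)$ intertwines the actions of $\cA(I')$ on $H_U$ and $H_{U\ot V}$.
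\end{Proposition}
\begin{proof}
Let $A$ be a neutral field and $\chi$ any field, localized in disjoint bounded intervals. The relation $\prec$ says $A\times\chi=\chi\times A$, that is,
\begin{equation}\label{eq:local}
m(\chi)m(A)=m(A)m(\chi).
\end{equation}
Two intervals of $S^1$ with disjoint closures can be moved into $\R$ simultaneously. Also, $\cA(I)$ is generated by the algebras of relatively compact subintervals. So $\cA$ is local. Isotony, covariance, positivity of the energy and cyclicity of $\Omega$ are clear. Translations act on $\cF_\one$ in a norm asymptotically abelian way, and $\omega$ is extremal invariant. Hence $\Omega$ spans the invariant vectors \cite[Section 4.3]{BR87}.

Fix a bounded $I$ and a bounded $J$ disjoint from it. The operators $m(\chi)\colon H_\one\to H_U$ with $\chi\in\cF_U(J)$ intertwine the actions of $\cF_\one(I)$, and their ranges are total. So the action on $H_U$ extends normally to $\cA(I)$. For simple $U$, the rotation by $2\pi$ is scalar on $H_U$. Conjugation by $\sU$ therefore extends $\pi_U$ consistently to all intervals. For general $U$ take direct sums. The last assertion follows from \eqref{eq:local} and covariance.
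\end{proof}

We now use the description of Connes fusion in Appendix~\ref{app}. For $\chi\in\cF_V(I)$, the operator $m(\chi)\colon H_\one\to H_V$ is $I$-bounded, and we abbreviate $L(m(\chi))$ to $L(\chi)$. We have
\[
L(\chi)^*L(\chi')=\pi_U(\chi^*\chi')=m(\chi)^*m(\chi')\quad\text{on }H_U,
\]
and $\cF_V(I)\Omega$ is dense in $H_V$. So there is a unique isometry
\[
\mu_{U,V}\colon H_U\boxtimes H_V\to H_{U\ot V},\qquad \mu_{U,V}L(\chi)=m(\chi).
\]
It does not change when $I$ is enlarged or shrunk. By Proposition~\ref{prop:net} it intertwines $\cA(I')$ for every bounded $I$, and hence all of $\cA$. These maps are natural, and they are associative because $\times$ is. The relation $\prec$ says that $\mu_{V,U}\,\varepsilon=c_{U,V}\,\mu_{U,V}$, where $\varepsilon$ is the braiding \eqref{eq:braiding}. Thus $U\mapsto\pi_U$ is a braided $*$-functor whose tensor structure is isometric, though possibly not unitary.

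\begin{proof}[Proof of {\rm(a)} $\Rightarrow$ {\rm(c)} in Theorem~\ref{thm:main}]
The maps $\mu$ embed $H_f^{\boxtimes n}$ into $H_{f^{\ot n}}$, equivariantly for $\B_n$. On the latter space $\B_n$ acts through $\End(f^{\ot n})$. So the statistics of $\pi_f$ is contained in that of $f$.

To see that $\pi_f$ has finite index, put $R'=\mu_{\bar f,f}^*R_f$ and $\bar R'=\mu_{f,\bar f}^*\bar R_f$. For $\chi\in\cF_f(I)$ we have $L(\chi)^*R'=m(\chi)^*R_f=m(\bar\chi)$ on $H_\one$. Hence, on $H_f$,
\[
L(\chi)^*(\bar R'^*\boxtimes1)(1\boxtimes R')=\bar R'^*L(\chi)^*L(R')=\bar R'^*L(\bar\chi)=\bar R_f^*\,m(\bar\chi)=m(\chi)^*.
\]
On $H_\one\boxtimes H_f=H_f$ the operators $L(\chi)^*=m(\chi)^*$ separate vectors. This proves one conjugate equation, and the other is symmetric.

So $\pi_f$ is a finite direct sum of irreducible representations. The group $\widetilde G$ acts trivially on the finite-dimensional commutant of $\pi_f$, so the summands are covariant. By Lemma~\ref{lem:rotation} one of them has lowest weight $h$.
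\end{proof}

\begin{proof}[Proof of {\rm(a)} $\Rightarrow$ {\rm(d)} in Theorem~\ref{thm:main}]
Assume that every simple $g\not\cong\one$ has positive spin. We show that $\mu_{U,f}$ is onto. Let $\chi_j=\psi[j,j+1)$. The operator $m(\chi_j)m(\chi_j)^*$ on $H_{U\ot f}$ has its range in that of $\mu_{U,f}$. It acts by composition with $1_U\ot\chi_j\chi_j^*$, and
\[
\chi_j\chi_j^*=(\bar R_f^*\ot1)\big(1_f\ot(\bar\chi_j\times\chi_j)\big).
\]
Decompose $\bar f\ot f$ into simple objects. For each summand $g\not\cong\one$, the components of $\bar\chi_j\times\chi_j$ form a bounded ordered family. Their averages over $1\le j\le n$ tend to $0$ in norm by Theorem~\ref{thm:spin}.

The neutral component contributes $d_f^{-1}\pi_{U\ot f}(A_j)$, where $A_j=\bar\chi_j^*\bar\chi_j$. By the mean ergodic theorem and uniqueness of the vacuum, the averages of $A_j\Omega$ tend to $\omega(A_0)\Omega$. By \eqref{eq:local}, the averages of $\pi_{U\ot f}(A_j)$ then tend strongly to $\omega(A_0)1$. Since $\omega(A_0)>0$, the map $\mu_{U,f}$ is onto.

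The same holds for $\bar f$. By associativity and naturality all $\mu_{U,V}$ are unitary. So $U\mapsto\pi_U$ is a unitary braided tensor functor, and it is faithful because $\cC$ is rigid with simple unit.

By Frobenius reciprocity, fullness reduces to $\Hom(\pi_\one,\pi_g)=0$ for simple $g\not\cong\one$. This space is finite-dimensional, so $\widetilde G$ acts trivially on it by conjugation. But by Lemma~\ref{lem:rotation} the rotation by $2\pi$ acts on it as $\theta_g^{-1}\ne1$. Hence it is zero.
\end{proof}

\section{Some concrete examples}\label{sec:examples}

\begin{Example}[\emph{Hecke algebras}]
Let $q=e^{2\pi i/(N+k)}$ and $[m]=\sin\frac{m\pi}{N+k}/\sin\frac{\pi}{N+k}$. The Jones--Wenzl representation \cite{We88} is given by $\sigma_i\mapsto q(1-e_i)-e_i$. Here the $e_i$ are projections, distant ones commute, and
\[
e_ie_{i+1}e_i-[2]^{-2}e_i=e_{i+1}e_ie_{i+1}-[2]^{-2}e_{i+1}.
\]
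They act in the GNS representation of the Markov trace with $\tr(e_i)=[N-1]/([2][N])$. Up to a phase, this is the braid representation of the vector sector $X$ of the loop group net of $SU(N)$ at level $k$ \cite{Wa98,Xu98}. Moreover $\bar X\ot X=\one\oplus f$, where the adjoint sector $f$ has lowest weight $N/(N+k)$.
\end{Example}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
The element $x=c_{X,X}-\tr(c_{X,X})$ is nonzero and centred, so $f$ is its only charge. Let $N\le k$. Then $s(f)=N/(N+k)$ by the spin--statistics theorem \cite{GL96}. Theorems~\ref{thm:growth} and~\ref{thm:lower} give the order $n^{k/(N+k)}$.

The antilinear automorphism $e_i\mapsto1-e_i$ exchanges the Markov traces for $(N,k)$ and $(k,N)$. It multiplies each $\sigma_i$, and hence each $\gamma_j$, by $-\bar q$. So the norms are symmetric in $N$ and $k$.
\end{proof}

\begin{Example}[\emph{Temperley--Lieb algebras}]
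For $N=2$ we obtain the Jones subfactors of index $4\cos^2(\pi/\ell)$, $\ell\ge4$, and the exponent is $1-2/\ell$. For $\ell=4$ this is the exponent $1/2$ of free random variables. As $\ell\to\infty$ it tends to the exponent $1$ of commuting ones. For $\ell=5$ the charge is the Fibonacci object, with $\kappa=3/5$.
\end{Example}

\begin{Example}[\emph{Anyon chains}]
Let $f$ have spin $h\in(0,1/2)$ and let $\phi\colon X\to f\ot X$. The operators $\phi_i^*\phi_j$ are string observables on the anyon chain $\End(X^{\ot n})$. Suppose that there are states $\omega_n$ with
\[
\sum_{i,j\le n}\omega_n(\phi_i^*\phi_j)\ge n^{2-2h-o(1)}
\]
along a subsequence. Then $\kappa(f)=1-h$, and Theorem~\ref{thm:main} provides a conformal net. The $\omega_n$ may be arbitrary trial states. So a lower bound for one two-point function, correct only in its exponent, is enough for an existence proof.
\end{Example}

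\appendix
\section{Braided categories, conformal nets and flat bundles}\label{app}

\subsection*{Categories}
We take $\cC$ and its module categories to be strict, and $\cC$ to have direct sums and subobjects. We denote by $R_U\colon\one\to\bar U\ot U$ and $\bar R_U\colon\one\to U\ot\bar U$ standard solutions of the conjugate equations, so that $\|R_U\|^2=d_U$ \cite{LR97}. The twist is natural and satisfies $\theta_{U\ot V}=(\theta_U\ot\theta_V)c_{V,U}c_{U,V}$. For simple $f$ it is a phase, $\theta_{\bar f}=\theta_f$, and
\begin{equation}\label{eq:twist}
R_f^*\,c_{f,\bar f}=\theta_f^{-1}\bar R_f^* .
\end{equation}
Bounded products of module $C^*$-categories are module $C^*$-categories, and so are their quotients by null sequences.

\subsection*{Conformal nets}
Let $\widetilde G$ be the universal cover of $G=PSL_2(\R)$. It has no nontrivial finite-dimensional unitary representations. In any unitary representation, translation-invariant vectors are $\widetilde G$-invariant. The generator of translations is positive if and only if the generator $L_0$ of rotations is positive; this is \emph{positive energy}.

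A \emph{conformal net} is an isotonous family of von Neumann algebras $\cA(I)$ on a separable Hilbert space, indexed by the open non-dense intervals of $S^1$. Algebras of disjoint intervals commute. The family is covariant under a positive energy representation $\sU$ of $G$, whose invariant vectors are the multiples of a cyclic vector $\Omega$. We use the standard consequences: the Reeh--Schlieder theorem, additivity, and Haag duality $\cA(I')=\cA(I)'$, where $I'$ is the interior of the complement of $I$.

$\Rep\cA$ is the category of locally normal representations on separable Hilbert spaces. By a \emph{sector} we mean such a representation which has finite index and is covariant under a positive energy representation of $\widetilde G$. Its \emph{lowest weight} is the lowest eigenvalue of $L_0$. A sector of a nontrivial net can be realized as an endomorphism localized in any given interval. An irreducible sector of lowest weight $h$ has twist $e^{\pm2\pi ih}$. For all this see \cite{GL96}.

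\subsection*{Connes fusion}
The tensor product of $\Rep\cA$ can also be described as follows \cite{Wa98,Gu21}. Let $H_\one$ be the vacuum space, let $H,K$ be representations and let $I\subset\R$ be a bounded interval. An operator $x\colon H_\one\to H$ is \emph{$I$-bounded} if it intertwines $\cA(I')$. It defines an operator $L(x)\colon K\to K\boxtimes H$ which intertwines $\cA(I')$. This operator is natural in $K$ and $H$, it does not change when $I$ is enlarged, and it equals $x$ for $K=H_\one$. For $I$-bounded operators with appropriate targets,
\[
L(x)^*L(y)=\pi_K(x^*y),\qquad L(y)L(x)=L(L(y)x),\qquad L(y)^*L(z)=L(L(y)^*z).
\]
If the vectors $x\Omega$ from some set are dense in $H$, the ranges of the $L(x)$ are total. Let $x$ and $y$ be bounded for disjoint intervals, with that of $x$ on the left. One of the two braidings is determined by
\begin{equation}\label{eq:braiding}
\varepsilon\,L(y)x\Omega=L(x)y\Omega .
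\end{equation}

\subsection*{Flat bundles}
We use the following form of the Riemann--Hilbert correspondence.

\begin{Theorem}[{\cite[Chapter II]{De70}}]\label{thm:deligne}
A finite-dimensional complex local system on a smooth affine variety is the system of flat sections of an algebraic vector bundle with a regular singular connection. The correspondence is compatible with duals. The global algebraic sections span every fibre, are stable under algebraic vector fields, and have moderate growth in flat frames.
\end{Theorem}

For a unitary local system on $\Conf_k/\C$, moderate growth of a section $\tau$ means that $\|\tau(z)\|\le C(1+|z|)^M|\Delta(z)|^{-M}$ for some $C$ and $M$.

\end{document}
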